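\documentclass{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemme}[theo]{Lemma}
\newtheorem{defi}[theo]{Definition}
\newtheorem{prop}[theo]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Sp}{\mathbb S^2}
\newcommand{\one}{\mathbf 1}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\cQ}{\mathcal Q}

\begin{document}
\title[Lyapunov functionals between entropy and Fisher information]{A continuum of Lyapunov functionals for the spatially homogeneous Boltzmann and Landau equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $H$ be the entropy and $M_s$ the Maxwellian with temperature $s$. We prove that, for every $s>0$, $H(f)-H(f*M_s)$ is a Lyapunov functional for the Landau equation, Coulomb potential included. The same holds for the Boltzmann equation with any angular kernel if $\gamma\in[-2,1]$, and with a class of kernels containing the screened Rutherford ones if $\gamma\in[-3,-2)$. The decay of the entropy and that of the Fisher information are the limits $s\to\infty$ and $s\to0$. The result applies to weak solutions. It bounds every Sobolev norm of $\sqrt f$ of order between $0$ and $1$, uniformly in time and in the grazing collisions limit.
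\end{abstract}
\maketitle

\section{Introduction and main result}

\subsection{The Boltzmann equation}
The velocity distribution $f_t(v)$, $v\in\R^3$, of a spatially homogeneous dilute gas solves
\begin{align}\label{boltz}
\partial_tf_t(v)=\int_{\R^3}dv_*\int_{\Sp}d\sigma'\,B(|v-v_*|,\theta)\big[f_t(v')f_t(v_*')-f_t(v)f_t(v_*)\big],
\end{align}
where $v',v_*'=\frac{v+v_*}2\pm\frac{|v-v_*|}2\sigma'$ and $\theta$ is the angle between $v-v_*$ and $\sigma'$. We assume that $B\geq0$ satisfies, with $\kappa=2$ or $\kappa=3$,
\begin{gather}
(r/\rho)^\kappa B(r,\theta)\leq B(\rho,\theta)\leq(\rho/r)B(r,\theta)\quad\text{for }0<r\leq\rho,\tag{{\bf A1($\kappa$)}}\\
\int_0^\pi\theta^2B(1,\theta)\sin\theta\,d\theta<\infty.\tag{{\bf A2}}
\end{gather}
If $B(r,\theta)\sin\theta=r^\gamma\beta(\theta)$, this means that $\gamma\in[-\kappa,1]$ and $\int_0^\pi\theta^2\beta(\theta)d\theta<\infty$. Kernels with and without cutoff are allowed.

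Let $p_u(\theta)$ be the kernel of $e^{u\Delta}$ on $\Sp$ with respect to the uniform probability, and let $p_\infty=1$. When $\kappa=3$ we also assume that for each $r>0$ there is a nonnegative measure $\omega_r$ such that
\begin{align}
B(r,\theta)=\int_{(0,\infty]}p_u(\theta)\,\omega_r(du).\tag{{\bf A3}}
\end{align}
Each function $e^{k\cos\theta}$, $k\geq0$, is such a mixture, see Hartman-Watson \cite{HW} or (\ref{vmf}) below. Hence ({\bf A3}) holds whenever $B$ is a completely monotone function of $1-\cos\theta$. For instance, ({\bf A1(3)}-{\bf A2}-{\bf A3}) are satisfied by
\begin{align}\label{examples}
\frac{r^\gamma}{\sin^{2+\nu}(\theta/2)},\qquad\frac{(r+h)^{-3}}{(\epsilon^2+\sin^2(\theta/2))^2},\qquad\frac{r}{(\epsilon^2+r^2\sin^2(\theta/2))^2},
\end{align}
for $\gamma\in[-3,1]$, $\nu\in(0,2)$, $\epsilon>0$ and $h\geq0$. The last two are screened Rutherford kernels.

\subsection{The Landau equation}
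When collisions become grazing, (\ref{boltz}) is replaced by
\begin{align}\label{landau}
\partial_tf_t(v)=\frac12\nabla\cdot\int_{\R^3}l(v-v_*)\big[f_t(v_*)\nabla f_t(v)-f_t(v)\nabla f_t(v_*)\big]dv_*,
\end{align}
with $l(z)=|z|^\gamma(|z|^2\mathrm{Id}-z\otimes z)$. The Coulomb potential corresponds to $\gamma=-3$.

\subsection{Notation}
For a probability density $f$ on $\R^3$ we set
\begin{align*}
m_k(f)=\int|v|^kf,\qquad H(f)=\int f\log f,\qquad I(f)=4\int|\nabla\sqrt f|^2.
\end{align*}
We write $\mathcal W_2$ for the quadratic Wasserstein distance, and $\|u\|_{\dot H^a}^2=\int|\eta|^{2a}|\hat u(\eta)|^2d\eta$ with the unitary Fourier transform.

Let $M_s(v)=(2\pi s)^{-3/2}e^{-|v|^2/2s}$. If $m_2(f)$ and $H(f)$ are finite, we define
\begin{align}\label{Es}
E_s(f):=H(f)-H(f*M_s),\qquad s>0.
\end{align}
This is the information which is lost when velocities are observed with precision $\sqrt s$. De Bruijn's identity (see Barron \cite{BAR}) reads $E_s(f)=\frac12\int_0^sI(f*M_u)du$, and $I(f*M_u)$ increases to $I(f)\in(0,\infty]$ as $u\downarrow0$. Moreover $-H(f*M_s)$ lies between $\frac32\log(2\pi es)$ and $\frac32\log(2\pi e(s+m_2(f)/3))$. Consequently,
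\begin{align}\label{limits}
\lim_{s\to0}E_s(f)=0,\quad\lim_{s\to0}\frac2sE_s(f)=I(f),\quad\lim_{s\to\infty}\Big(E_s(f)-\frac32\log(2\pi es)\Big)=H(f).
\end{align}

\subsection{The main results}
We consider three cases.
\begin{itemize}
\item[(L)] The Landau equation with $\gamma\in[-3,1]$.
\item[(B2)] The Boltzmann equation under ({\bf A1(2)}-{\bf A2}).
\item[(B3)] The Boltzmann equation under ({\bf A1(3)}-{\bf A2}-{\bf A3}).
\end{itemize}
Case (B2) contains hard spheres and all the forces $1/r^n$ with $n\geq7/3$. Our weak solutions are Villani's $H$-solutions with a bounded moment of order $7$, see Definition \ref{weak}. We denote by $D$ the entropy dissipation.

\begin{theo}\label{main}
In each of the cases (L), (B2), (B3), every weak solution $(f_t)_{t\in[0,T]}$ satisfies
\begin{align*}
E_s(f_t)\leq E_s(f_0)\qquad\text{for all }s>0,\ t\in[0,T].
\end{align*}
More generally, $E_s(f_t)\leq E_s(f_{t'})$ whenever $t'\leq t$ and $H(f_t)+\int_{t'}^tD(f_u)du\leq H(f_{t'})$. In particular, $t\mapsto E_s(f_t)$ is nonincreasing if the entropy identity holds.
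\end{theo}

Integrating in $s$ gives a scale of a priori estimates.

\begin{theo}\label{sobolev}
For $a\in(0,1]$ there is a constant $C_a$, depending only on $a$, such that in each of the three cases every weak solution satisfies
\begin{align*}
\|\sqrt{f_t}\|_{\dot H^a}\leq C_a\|\sqrt{f_0}\|_{\dot H^a}\qquad\text{for all }t\in[0,T].
\end{align*}
One can take $C_1=1$, that is, $I(f_t)\leq I(f_0)$.
\end{theo}

The constant depends neither on $T$ nor on the kernel. By Sobolev's inequality, $f_t$ remains bounded in $L^{3/(3-2a)}$ if $\sqrt{f_0}\in H^a$.

We finally apply these bounds to the grazing collisions limit. As in Godinho \cite{GOD}, take $\beta$ with $\int_0^\pi\theta^2\beta(\theta)d\theta=4/\pi$ and $c_1\theta^{-1-\nu}\leq\beta(\theta)\leq c_2\theta^{-1-\nu}$, where $\nu\in(0,2)$ and $c_1,c_2>0$, and set
\begin{align}\label{Beps}
B_\epsilon(r,\theta)\sin\theta=r^\gamma\frac{\pi^3}{\epsilon^3}\beta\Big(\frac{\pi\theta}\epsilon\Big)\one_{\theta<\epsilon}.
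\end{align}

\begin{theo}\label{grazing}
(i) Let $f$ and $g$ be weak solutions of any two of the equations in (L), (B2), (B3), with the same initial condition $f_0$. For all $s>0$ and $t\in[0,T]$,
\begin{align*}
\|f_t-g_t\|_{L^1}&\leq4\sqrt{2E_s(f_0)}+s^{-1/2}\,\mathcal W_2(f_t,g_t),\\
|H(f_t)-H(g_t)|&\leq E_s(f_0)+C\,\mathcal W_2(f_t,g_t),
\end{align*}
where $C$ depends only on $s$ and $m_2(f_0)$.\\
(ii) Let $\gamma\in(-2,0)$, $p\geq5$ and $\sqrt{f_0}\in H^a$ with $|\gamma|/2<a\leq1$. Let $T>0$ be arbitrary. Let $f^\epsilon$ be a weak solution to (\ref{boltz}) with kernel (\ref{Beps}) and $g$ a weak solution to (\ref{landau}) with $\sup_{[0,T]}m_{p+2}(g_t)<\infty$, both starting from $f_0$. Then, with $C$ independent of $\epsilon\in(0,1)$,
\begin{align*}
\sup_{[0,T]}\mathcal W_2(f_t^\epsilon,g_t)\leq C\epsilon^{\frac p{2p+3}},\qquad\sup_{[0,T]}\|f_t^\epsilon-g_t\|_{L^1}\leq C\epsilon^{\frac a{1+a}\cdot\frac p{2p+3}}.
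\end{align*}
\end{theo}

By (\ref{limits}), Point $(i)$ turns any convergence in $\mathcal W_2$ into convergence in $L^1$ and in entropy, with the same uniformity in time. It requires no regularity of $f_0$ beyond finite entropy, and it covers the Coulomb kernels in (\ref{examples}). The first rate in Point $(ii)$ is that of \cite{GOD}, where it is local in time for $\gamma\leq-1$. We do not claim that it is optimal.

\subsection{Comments and main difficulties}
The results of \cite{GOD} for very soft and Coulomb potentials are local in time because the available a priori bounds were local. A global bound is given by the Fisher information. Its decay was proved by McKean \cite{McK} for Kac's model, and by Toscani \cite{TOS} and Villani \cite{VILF} for Maxwellian molecules. Guillen-Silvestre \cite{GS} proved it for the Landau equation, including the Coulomb case, and Imbert-Silvestre-Villani \cite{ISV} for the Boltzmann equation. These two papers deal with smooth solutions. Tabary \cite{TAB} has a weak-strong uniqueness theorem for the Landau equation.

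Guillen and Silvestre asked whether other functionals share the structure of $H$ and $I$ which their method uses. Merz-Zacher \cite{MZ} showed that nonlocal Fisher informations can be lifted to two particles, but we know of no decay result for them along (\ref{boltz}) or (\ref{landau}). The entropy dissipation is not always monotone, even for hard spheres, see Silvestre \cite{SIL}.

For Maxwellian molecules, the collision flow commutes with the convolution by $M_s$, a fact exploited by Carlen-Carvalho \cite{CC}. Theorem \ref{main} then reduces to $D(f*M_s)\leq D(f)$, which follows from convexity, and we regard this case as known. To our knowledge, the theorem is new for all $\gamma\neq0$. It contains the monotonicity theorem of \cite{GS} for $\gamma\in[-3,1]$ as a limit, and differs from it in two ways.

First, $E_s$ is finite as soon as the entropy is. For the Landau-Coulomb equation, the exponent $a=1/2$ in Theorem \ref{sobolev} corresponds to the critical space $L^{3/2}$ of Golding-Gualdani-Loher \cite{GGL}; see Dong-Guo-Ji \cite{DGJ} for the critical spaces of the Boltzmann equation. The bounds with $a<1/2$ are thus supercritical. Second, $E_s$ differs from $H$ by a smooth functional. This is why no regularity of the solution is needed.
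\vskip0.3cm

The main difficulty is that, when $\gamma\neq0$, the noise changes the relative speed of two particles, and hence their collision rate. For a fixed $s$ this change is not small, and the ratio of the two rates is unbounded. We show that the resulting error is paid for by the effect of the same noise on the \emph{direction} of the relative velocity. The skew-product decomposition of Brownian motion separates these two effects. It reduces the problem to an inequality for a one-dimensional Brownian motion with drift.

The doubling of variables and the polar coordinates come from \cite{GS}. The estimates on the sphere in Lemma \ref{sphere} are due to Ji \cite{JI} and to \cite{ISV}, where mixtures of heat kernels were introduced in this context. The null term added in Proposition \ref{reduction} is the one in the Donsker-Varadhan variational formula.

We do not treat arbitrary angular kernels when $\gamma<-2$. Assumption ({\bf A3}) is used only to get Lemma \ref{sphere}-$(iii)$ with $\Lambda=3$. We have not proved this inequality for the sharply truncated kernels of \cite{GOD}, nor for the exact kernels of the forces $1/r^n$ with $2<n<7/3$.

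\subsection{Plan of the paper}
Section 2 defines weak solutions and computes the evolution of $H(f_t*M_s)$. In Section 3 we state a functional inequality and deduce the three theorems from it. Section 4 reduces this inequality to a problem on one sphere. We solve that problem in Section 5 for (B2), and in Section 6 for (L) and (B3). The appendix contains three technical lemmas.

\section{Weak solutions}

\subsection{Preliminary observations}
For $x=(v,v_*)\in\R^6$ we use the orthogonal coordinates
\begin{align*}
c=\frac{v+v_*}{\sqrt2},\qquad\frac{v-v_*}{\sqrt2}=r\sigma,\quad r>0,\ \sigma\in\Sp.
\end{align*}
A collision preserves $c$ and $r$ and changes $\sigma$ into $\sigma'$. A function $\Psi$ on $\R^6$ defines functions $\Psi_{c,r}$ on $\Sp$, and $\int_{\R^6}\Psi=\int\av{\Psi_{c,r}}dm$, where $\av\cdot$ is the average on $\Sp$ and $dm=4\pi r^2drdc$. If $F=f\otimes f$, each $F_{c,r}$ is \emph{even}.

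We write $\av\cdot_\theta$ for the average over the pairs $(\sigma,\sigma')$ at angle $\theta$, and $h=h(\sigma)$, $h'=h(\sigma')$ inside such averages. We denote by $K_\theta h(\sigma)$ the average of $h$ on the circle at angle $\theta$ from $\sigma$. For $h\geq0$ we set $i(h)=4\av{|\nabla_\sigma\sqrt h|^2}\in[0,\infty]$.

For the Boltzmann equation, we put $b_r(d\theta)=2\pi B(\sqrt2r,\theta)\sin\theta\,d\theta$ and
\begin{align*}
L_r&=\int(K_\theta-\mathrm{Id})\,b_r(d\theta),&D_r(h)&=\frac12\int\Big\langle(h'-h)\log\frac{h'}h\Big\rangle_\theta b_r(d\theta),\\
\mu_r&=\frac12\int\sin^2\theta\,b_r(d\theta),&J_r(h)&=\int\big\langle(\sqrt{h'}-\sqrt h)^2\big\rangle_\theta\,b_r(d\theta).
\end{align*}
For the Landau equation, we put $\alpha_r=(\sqrt2r)^\gamma$, $\kappa=3$ and
\begin{align*}
L_r=2\alpha_r\Delta_\sigma,\qquad D_r(h)=2\alpha_ri(h),\qquad\mu_r=4\alpha_r,\qquad J_r(h)=\alpha_ri(h).
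\end{align*}
In all cases $L_r$ is symmetric, $D_r$ is convex and rotation invariant, and $J_r\leq D_r/2$. Moreover,
\begin{align}\label{growth}
\int\theta^2b_r(d\theta)\leq C(r^{-3}+r),\qquad\alpha_r\leq C(r^{-3}+r).
\end{align}
Since $2(b-a)^2\leq(a+b)(b-a)\log(b/a)$, the Cauchy-Schwarz inequality gives
\begin{align}\label{pinsker}
\av{|h'-h|}_\theta^2\leq\av h\Big\langle(h'-h)\log\frac{h'}h\Big\rangle_\theta,\qquad\av{|\nabla_\sigma h|}^2\leq\av h\,i(h).
\end{align}

\subsection{The notion of solution}
Let $F=f\otimes f$. The entropy dissipation is
\begin{align*}
D(f)=\frac12\int D_r(F_{c,r})\,dm.
\end{align*}
For a test function $\phi$ we set $\Phi(x)=\phi(v)+\phi(v_*)$ and
\begin{align*}
\cQ(f,\phi)=\frac14\iint\av{(F'-F)(\Phi'-\Phi)}_\theta\,b_r(d\theta)dm\quad\text{or}\quad\cQ(f,\phi)=\int\alpha_r\av{\nabla_\sigma F\cdot\nabla_\sigma\Phi}dm,
\end{align*}
for (\ref{boltz}) and (\ref{landau}) respectively. We denote by $|\cQ|(f,\phi)$ the same expression with absolute values inside. Suppose that
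\begin{align}\label{test}
|\nabla_\sigma\Phi(x)|\leq A\min(r,r^2)(1+|x|^2).
\end{align}
The right-hand side is constant on each sphere, so $|\Phi'-\Phi|$ is at most $\theta$ times it. Since $(r^{-3}+r)\min(r^2,r^4)(1+|x|^2)^2\leq C(1+|x|^7)$, we get from (\ref{growth}), (\ref{pinsker}) and the Cauchy-Schwarz inequality
\begin{align}\label{CS}
|\cQ|(f,\phi)\leq CA\big(D(f)(1+m_7(f))\big)^{1/2}.
\end{align}
Condition (\ref{test}) holds for $\phi\in C_b^2$, because $|\nabla_\sigma\Phi|\leq r|\nabla\phi(v)-\nabla\phi(v_*)|$. When the right-hand side of (\ref{CS}) is finite and $\phi$ is $C^2$, an integration by parts on each sphere gives
\begin{align}\label{Qform}
2\cQ(f,\phi)=-\int\av{F_{c,r}\,L_r\Phi_{c,r}}\,dm.
\end{align}

\begin{defi}\label{weak}
A measurable family $(f_t)_{t\in[0,T]}$ of probability densities is a weak solution if $\sup_{[0,T]}m_7(f_t)<\infty$ and if, for all $t\in[0,T]$ and all $\phi\in C_b^2(\R^3)$,
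\begin{gather*}
m_2(f_t)=m_2(f_0),\qquad H(f_t)+\int_0^tD(f_u)du\leq H(f_0)<\infty,\\
\int\phi f_t=\int\phi f_0-\int_0^t\cQ(f_u,\phi)du.
\end{gather*}
\end{defi}

We refer to Villani \cite{VIL} and Carlen-Carvalho-Lu \cite{CCL} for the construction of $H$-solutions, which plays no role below. When $\gamma\geq-2$, (\ref{Qform}) shows that they are weak solutions in the usual sense, which is the one used in \cite{GOD}.

\subsection{The entropy of the smoothed solution}

\begin{lemme}\label{logg}
Let $f$ be a probability density and $g=f*M_s$. There is $C$ depending only on $s$ and $m_2(f)$ such that
\begin{align*}
|\log g(y)|+|\nabla\log g(y)|^2+|\nabla^2\log g(y)|\leq C(1+|y|^2).
\end{align*}
\end{lemme}

\textbf{Proof.} We have $g\leq M_s(0)$, and Jensen's inequality bounds $\log g$ from below. Let $\pi_y(dv)=f(v)M_s(y-v)dv/g(y)$. Then $s\nabla\log g(y)=\int(v-y)\pi_y(dv)$ and $s^2\nabla^2\log g(y)=\mathrm{Cov}(\pi_y)-s\,\mathrm{Id}$. As $M_s(y-v)$ is a decreasing function of $|v-y|$, we have $\int|v-y|^2\pi_y(dv)\leq\int|v-y|^2f(v)dv\leq2m_2(f)+2|y|^2$. \hfill$\square$

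\begin{lemme}\label{chain}
For any weak solution, any $s>0$ and any $t'\leq t$,
\begin{align*}
H(f_t*M_s)=H(f_{t'}*M_s)-\int_{t'}^t\cQ\big(f_u,M_s*\log(f_u*M_s)\big)du.
\end{align*}
\end{lemme}

\textbf{Proof.} Set $\phi_y=M_s(y-\cdot)$ and $g_u(y)=\int\phi_yf_u$. For each $y$, the function $u\mapsto g_u(y)$ is absolutely continuous, bounded, and bounded away from $0$. Thus
\begin{align*}
(g_t\log g_t)(y)-(g_{t'}\log g_{t'})(y)=-\int_{t'}^t(1+\log g_u(y))\,\cQ(f_u,\phi_y)\,du.
\end{align*}
We have $\int(1+|y|^2)|\nabla_\sigma\Phi_y(x)|dy\leq C\min(r,r^2)(1+|x|^2)$. The proof of (\ref{CS}) then gives $\int(1+|y|^2)|\cQ|(f_u,\phi_y)dy\leq CD(f_u)^{1/2}$, which is integrable in time. By Lemma \ref{logg} we may integrate in $y$ and use Fubini's theorem. We conclude since $\int(1+\log g_u(y))\phi_y\,dy=1+M_s*\log g_u$. \hfill$\square$

\section{A general estimate}

The main results rest on the following inequality. It says that the entropy of the smoothed distribution cannot decrease faster than the true entropy.

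\begin{theo}\label{general}
Let $f$ be a probability density with $m_7(f)<\infty$ and $D(f)<\infty$. In each of the cases (L), (B2), (B3), and for all $s>0$,
\begin{align*}
\cQ\big(f,M_s*\log(f*M_s)\big)\leq D(f).
\end{align*}
\end{theo}

Its proof occupies Sections 4, 5 and 6.
\vskip0.3cm

\textbf{Proof of Theorem \ref{main}.} Lemma \ref{chain} and Theorem \ref{general} give
\begin{align*}
E_s(f_t)-E_s(f_{t'})\leq H(f_t)-H(f_{t'})+\int_{t'}^tD(f_u)du\leq0.
\end{align*}
\hfill$\square$

\textbf{Proof of Theorem \ref{sobolev}.} For $a=1$, divide by $s$ in Theorem \ref{main} and use (\ref{limits}). For $a\in(0,1)$, apply Lemma \ref{compare} with $b=a/2$, multiply by $s^{-1-a}$ and integrate over $s>0$. This gives
\begin{align*}
C^{-1}\|\sqrt f\|_{\dot H^a}^2\leq\int_0^\infty E_s(f)\frac{ds}{s^{1+a}}\leq C\|\sqrt f\|_{\dot H^a}^2,
\end{align*}
with $C$ depending only on $a$. Theorem \ref{main} applies to the middle term. \hfill$\square$
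\vskip0.3cm

\textbf{Proof of Theorem \ref{grazing}.} For a density $f=u^2$, the Cauchy-Schwarz inequality and Lemma \ref{compare} give
\begin{align*}
\|f-f*M_s\|_{L^1}^2&\leq4\int M_s(y)\|u(\cdot-y)-u\|_{L^2}^2dy\\
&=8\int(1-e^{-s|\eta|^2/2})|\hat u(\eta)|^2d\eta\leq8E_s(f).
\end{align*}
Since $\|M_s(\cdot-y)-M_s\|_{L^1}\leq|y|/\sqrt s$, we also have $\|(f_t-g_t)*M_s\|_{L^1}\leq s^{-1/2}\mathcal W_2(f_t,g_t)$. The first inequality of $(i)$ now follows from Theorem \ref{main}. Next, the relative entropy being nonnegative,
\begin{align*}
H(f_t*M_s)-H(g_t*M_s)\leq\int(f_t-g_t)\,M_s*\log(f_t*M_s)\leq C\,\mathcal W_2(f_t,g_t),
\end{align*}
because the gradient of the test function is bounded by $C(1+|v|)$. We can exchange $f$ and $g$, and both $E_s(f_t)$ and $E_s(g_t)$ lie in $[0,E_s(f_0)]$. This proves $(i)$.

For $(ii)$ we use the following result of \cite[Theorem 3.1 and proof of Theorem 1.1]{GOD}. Suppose that $f^\epsilon$ and $g$ are bounded in $L^\infty([0,T],L^q)$ uniformly in $\epsilon$ for some $q>3/(3+\gamma)$, and that $\sup_{[0,T]}m_{p+2}(g_t)<\infty$. Then $\sup_{[0,T]}\mathcal W_2(f^\epsilon_t,g_t)\leq C\epsilon^{p/(2p+3)}$.

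The kernels (\ref{Beps}) belong to case (B2). Theorem \ref{sobolev} thus gives the required bound with $q=3/(3-2a)$, and $q>3/(3+\gamma)$ since $2a>|\gamma|$. Finally $E_s(f_0)\leq Cs^a$ by Lemma \ref{compare}, and we apply $(i)$ with $s^{(1+a)/2}=\epsilon^{p/(2p+3)}$. \hfill$\square$

\section{Probabilistic interpretation of the smoothing}

We fix $s>0$. We denote by $P_s$ the convolution by $M_s\otimes M_s$ on $\R^6$ and by $Q_t=e^{t\Delta_\sigma}$ the heat semigroup on $\Sp$.

\subsection{The skew-product}
In our coordinates, $P_s$ consists in running two independent standard Brownian motions of $\R^3$ during a time $s$, one from $c$ and one from $r\sigma$. Let $Z$ be the final position of the first one. Let $(R_u)_{u\geq0}$ be the norm of the second one, and set
\begin{align*}
S_u=\frac12\int_0^u\frac{dw}{R_w^2},\qquad R=R_s,\qquad S=S_s.
\end{align*}
By the skew-product decomposition (It\^o-McKean \cite[Section 7.15]{IM}), the direction of the second motion at time $u$ is $\Theta_{S_u}$. Here $\Theta$ is a diffusion with generator $\Delta_\sigma$ started at $\sigma$, independent of $(R_u)_{u\geq0}$. Moreover $R_u=r\exp(\xi_{S_u})$, where $\xi$ is a real diffusion with generator $\partial^2+\partial$ started at $0$. Thus
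\begin{align}\label{xi}
\log\frac Rr=\xi_S,\qquad\{S>t\}=\Big\{2r^2\int_0^te^{2\xi_u}du<s\Big\},\qquad\E[e^{p\xi_t}]=e^{p(p+1)t}.
\end{align}
The law of $(Z,R,S)$ depends on $(c,r)$ but not on $\sigma$, and
\begin{align}\label{skew}
(P_s\Psi)_{c,r}=\E\big[Q_S\Psi_{Z,R}\big].
\end{align}
The Gaussian density shows that, given $R$, the final direction $\sigma'$ has a density proportional to $\exp(\frac{rR}s\sigma\cdot\sigma')$. Hence, for an even function $h$,
\begin{align}\label{vmf}
\E[Q_Sh\,|\,Z,R]=V_{rR/s}h,\qquad\text{where $V_k$ has the kernel }\frac{k}{\sinh k}\cosh(k\,\sigma\cdot\sigma').
\end{align}

\subsection{Reduction to one sphere}
We set $\chi(y)=\cosh(\kappa y)-1$. The next lemma measures the cost of a change of the relative speed.

\begin{lemme}\label{legendre}
Let $h>0$ and $\psi$ be smooth functions on $\Sp$. For all $r,\rho>0$,
\begin{align*}
-\big\langle h\,(L_r\psi+e^{-\psi}L_\rho e^\psi)\big\rangle\leq D_r(h)+\chi\Big(\log\frac\rho r\Big)J_r(h).
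\end{align*}
\end{lemme}

\textbf{Proof.} In the Landau case, the left-hand side equals
\begin{align*}
2\big\langle(\alpha_r+\alpha_\rho)\nabla_\sigma h\cdot\nabla_\sigma\psi-\alpha_\rho h|\nabla_\sigma\psi|^2\big\rangle\leq\frac{(\alpha_r+\alpha_\rho)^2}{2\alpha_\rho}i(h)=\alpha_r\Big(1+\cosh\log\frac{\alpha_r}{\alpha_\rho}\Big)i(h),
\end{align*}
and we use that $|\gamma|\leq3$. In the Boltzmann case, set $\alpha=B(\sqrt2r,\theta)$, $\tilde\alpha=B(\sqrt2\rho,\theta)$ and $y=\psi'-\psi$. Exchanging $\sigma$ and $\sigma'$, we write the left-hand side as
\begin{align*}
\pi\int_0^\pi\Big\langle\alpha(h'-h)y-\tilde\alpha\big[h(e^y-1)+h'(e^{-y}-1)\big]\Big\rangle_\theta\sin\theta\,d\theta.
\end{align*}
By ({\bf A1($\kappa$)}), either $\alpha=\tilde\alpha=0$, or both are positive and $(\alpha-\tilde\alpha)^2/\tilde\alpha\leq2\alpha\chi(\log(\rho/r))$. Lemma \ref{elementary} gives the result. \hfill$\square$
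\vskip0.3cm

For an even integrable function $h\geq0$ on $\Sp$, we define
\begin{align*}
A_r(h)&=\E\big[D_r(Q_Sh)+\chi(\xi_S)J_r(Q_Sh)\big],\\
\tilde A_r(h)&=\E\big[\big(1+\tfrac12\chi(\xi_S)\big)D_r(V_{rR/s}h)\big].
\end{align*}

\begin{prop}\label{reduction}
Let $f$ be as in Theorem \ref{general} and $F=f\otimes f$. Then
\begin{align*}
2\cQ\big(f,M_s*\log(f*M_s)\big)\leq\int\min\big\{A_r(F_{c,r}),\tilde A_r(F_{c,r})\big\}\,dm.
\end{align*}
\end{prop}

\textbf{Proof.} Let $g=f*M_s$, $G=P_sF=g\otimes g$ and $\psi=\log G$.

\underline{Step 1}: for $\phi=M_s*\log g$ we have $\Phi=P_s\psi$, and (\ref{test}) holds by Lemma \ref{logg}. The same lemma shows that the $C^2$ norm of $\psi_{c,r}$ grows polynomially in $(c,r)$. We can thus apply $L_r$ inside the expectation in (\ref{skew}). Since $Q_t$ is symmetric and commutes with $L_r$, (\ref{Qform}) becomes
\begin{align}\label{step1}
2\cQ(f,\phi)=-\int\E\big\langle(Q_SF_{c,r})\,L_r\psi_{Z,R}\big\rangle\,dm.
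\end{align}

\underline{Step 2}: let $L$ be the operator on $\R^6$ which acts as $L_r$ on each sphere of radius $r$. We check that $LG$ is integrable. By (\ref{growth}) and Lemma \ref{logg}, $|L\psi(x)|\leq C(r^{-2}+r^3)(1+|x|^2)$. As $r^{-2}$ is locally integrable in $\R^3$, this gives $P_s|L\psi|\leq C(1+|x|^5)$, so that $GL\psi\in L^1(\R^6)$.

The function $LG-GL\psi$ is nonnegative by convexity of the exponential. Its average on each sphere is $-\av{GL\psi}$, because $\av{LG}=0$. It is therefore integrable. Hence $LG\in L^1(\R^6)$ and $\int LG=0$. We write $\int LG=\int F\,P_s(e^{-\psi}Le^\psi)$ and use (\ref{skew}):
\begin{align}\label{step2}
0=\int\E\big\langle(Q_SF_{c,r})\,e^{-\psi_{Z,R}}L_Re^{\psi_{Z,R}}\big\rangle\,dm,
\end{align}
the integral being absolutely convergent.

\underline{Step 3}: subtracting (\ref{step2}) from (\ref{step1}), we get
\begin{align*}
2\cQ(f,\phi)=-\int\E\big\langle(Q_SF_{c,r})\big(L_r\psi_{Z,R}+e^{-\psi_{Z,R}}L_Re^{\psi_{Z,R}}\big)\big\rangle\,dm.
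\end{align*}
For almost every $(c,r)$, $F_{c,r}$ is integrable, so $Q_SF_{c,r}$ is either zero or smooth and positive. Lemma \ref{legendre} then bounds the contribution of $(c,r)$ by $A_r(F_{c,r})$. We may also condition on $(Z,R)$ first, which replaces $Q_S$ by $V_{rR/s}$ by (\ref{vmf}). Lemma \ref{legendre} and $J_r\leq D_r/2$ then give the bound $\tilde A_r(F_{c,r})$. \hfill$\square$
\vskip0.3cm

To prove Theorem \ref{general}, it remains to show that
\begin{align}\label{goal}
\min\{A_r(h),\tilde A_r(h)\}\leq D_r(h)
\end{align}
for all $r>0$ and all even integrable $h\geq0$. From now on we fix such $r$ and $h$, with $\av h>0$ and $D_r(h)<\infty$, and we set $h_t=Q_th$.

\section{Hard and soft potentials}

The lemmas of this section hold in the three cases. We set $\Lambda=1$ in case (B2), and $\Lambda=3$ in cases (L) and (B3).

\subsection{Estimates on the sphere}

\begin{lemme}\label{sphere}
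(i) The function $t\mapsto e^{11t}i(h_t)$ is nonincreasing on $(0,\infty)$.\\
(ii) For $t>0$, $J_r(h_t)\leq\frac14\mu_r\,i(h_t)$.\\
(iii) For $t>0$, $D_r(h_t)+\Lambda\mu_r\int_0^ti(h_u)du\leq D_r(h)$.
\end{lemme}

\textbf{Proof.} Ji \cite[Theorem 1.1]{JI} proved that every smooth positive even function $w$ on $\Sp$ satisfies
\begin{align*}
\big\langle w\,(|\nabla_\sigma^2\log w|^2+|\nabla_\sigma\log w|^2)\big\rangle\geq\frac{11}2\,i(w).
\end{align*}
For $w=h_t$ the left-hand side is $-\frac12\frac d{dt}i(h_t)$, which gives $(i)$.

The operator $Q_u$ is an average of rotations, so $D_r(h_u)\leq D_r(h)$ by convexity. For $(iii)$ it thus suffices to show that $-\frac d{dt}D_r(h_t)\geq\Lambda\mu_ri(h_t)$ for $t>0$. In the Landau case this follows from $(i)$, and $(ii)$ is an equality.

We turn to the Boltzmann case, following \cite{ISV}, and write $w=h_t$. On each great circle, $\sqrt w$ is $\pi$-periodic. Expanding it in Fourier series, using $|\sin j\theta|\leq|j|\sin\theta$ for integers $j$, and averaging over the circles, we get
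\begin{align*}
\big\langle(\sqrt{w'}-\sqrt w)^2\big\rangle_\theta\leq\frac{\sin^2\theta}2\av{|\nabla_\sigma\sqrt w|^2}=\frac{\sin^2\theta}8\,i(w).
\end{align*}
This is $(ii)$.

Let $X=\sigma\times\nabla_\sigma$, whose three components generate the rotations. We have $|Xw|=|\nabla_\sigma w|$ and $X\cdot X=\Delta_\sigma$. Set $U=X\log w$. Fix a pair $(\sigma_0,\sigma_0')$ at angle $\theta$. Then $\av\cdot_\theta$ is the average over the pairs $(O\sigma_0,O\sigma_0')$, $O\in SO(3)$, and $h_t(O\sigma_0)$, $h_t(O\sigma_0')$ solve the same heat equation on $SO(3)$. The Hessian of $(b-a)\log(b/a)$ is $(a+b)(da/a-db/b)^2$. Therefore
\begin{align*}
-\frac d{dt}D_r(h_t)=\frac12\int\av{(w+w')|U-U'|^2}_\theta\,b_r(d\theta)=\int\av{w|U-U'|^2}_\theta\,b_r(d\theta).
\end{align*}
Since $U'\perp\sigma'$, we have $|U-U'|\geq|U\cdot\sigma'|$. Since $U\perp\sigma$, the average of $(U\cdot\sigma')^2$ for fixed $\sigma$ is $\frac12|U|^2\sin^2\theta$. This gives $(iii)$ with $\Lambda=1$.

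Under ({\bf A3}) it suffices, by linearity, to treat one kernel $p_u$. Let $\sigma$ be uniform and let $\sigma'$ have the density $p_u$ given $\sigma$. For fixed $\sigma'$ we minimize over the value of $U'$. Using $Q_u(wU)=XQ_uw$ and then $(i)$, we get
\begin{align*}
\E\big[w|U-U'|^2\big]\geq i(w)-i(Q_uw)\geq(1-e^{-6u})\,i(w)=\frac32\E[\sin^2\theta]\,i(w).
\end{align*}
The last equality holds because $1-\frac32\sin^2\theta$ is a spherical harmonic of degree $2$. This gives $(iii)$ with $\Lambda=3$. \hfill$\square$

\subsection{A one-dimensional criterion}
For $t_0>0$ we consider the inequality
\begin{align}\label{crit}
\E\big[\chi(\xi_S)e^{-11S}\one_{S\leq t_0}\big]\leq4\Lambda\,\E\int_0^{S\wedge t_0}e^{-11t}dt.
\end{align}

\begin{lemme}\label{layer}
If (\ref{crit}) holds for all $t_0\in(0,\infty)$, then $A_r(h)\leq D_r(h)$.
\end{lemme}

\textbf{Proof.} By monotone convergence, (\ref{crit}) also holds for $t_0=\infty$. By Lemma \ref{sphere}-$(i)$, there is a nonnegative measure $n$ on $(0,\infty]$ such that $i(h_t)=e^{-11t}\int\one_{t\leq t_0}\,n(dt_0)$. Integrating (\ref{crit}) against $n$ gives $\E[\chi(\xi_S)i(h_S)]\leq4\Lambda\E\int_0^Si(h_t)dt$. Points $(ii)$ and $(iii)$ of the same lemma then yield
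\begin{align*}
A_r(h)\leq\E\Big[D_r(h_S)+\Lambda\mu_r\int_0^Si(h_t)dt\Big]\leq D_r(h).
\end{align*}
\hfill$\square$

\begin{lemme}\label{correlation}
Let $\varphi$ be a nondecreasing function with at most exponential growth such that $\chi''+\chi'-11\chi-4\Lambda\leq\varphi$. If $\E[\varphi(\xi_t)]\leq0$ for all $t\leq t_0$, then (\ref{crit}) holds for this $t_0$.
\end{lemme}

\textbf{Proof.} Since $\chi\geq0$ and $\chi(0)=0$, It\^o's formula at the bounded stopping time $S\wedge t_0$ gives
\begin{align*}
\E\big[\chi(\xi_S)e^{-11S}\one_{S\leq t_0}\big]&\leq\E\big[\chi(\xi_{S\wedge t_0})e^{-11(S\wedge t_0)}\big]\\
&\leq4\Lambda\,\E\int_0^{S\wedge t_0}e^{-11t}dt+\int_0^{t_0}e^{-11t}\,\E\big[\varphi(\xi_t)\one_{S>t}\big]dt.
\end{align*}
Fix $t\in(0,t_0]$. The bridge $(\xi_u-\frac ut\xi_t)_{u\leq t}$ is independent of $\xi_t$. By (\ref{xi}), $\mathbb P(S>t\,|\,\xi_t=y)$ is thus a nonincreasing function of $y$. A nondecreasing and a nonincreasing function of $\xi_t$ are negatively correlated, so
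\begin{align*}
\E\big[\varphi(\xi_t)\one_{S>t}\big]\leq\E[\varphi(\xi_t)]\,\mathbb P(S>t)\leq0.
\end{align*}
\hfill$\square$

\subsection{Proof of Theorem \ref{general} in case (B2)}
Here $\kappa=2$ and $\Lambda=1$. Since $e^{2y}+e^{-2y}\geq2$,
\begin{align*}
(\chi''+\chi'-11\chi)(y)-4=7-\frac52e^{2y}-\frac92e^{-2y}\leq2(1-e^{-2y})=:\varphi(y).
\end{align*}
The function $\varphi$ is increasing, and $\E[\varphi(\xi_t)]=2(1-e^{2t})\leq0$ for all $t$ by (\ref{xi}). Lemmas \ref{correlation} and \ref{layer} give (\ref{goal}). \hfill$\square$

\section{Very soft potentials and the Coulomb case}

We now treat (L) and (B3), so that $\kappa=3$ and $\Lambda=3$. The difficulty is that $\E[e^{3\xi_t}]=e^{12t}$ is no longer compensated by the decay $e^{-11t}$. We use $A_r$ when $r\geq\sqrt s/10$ and $\tilde A_r$ otherwise.

\subsection{Relative speeds which are not small}

\begin{lemme}\label{bessel}
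If $\zeta:=s/r^2\leq100$, then $\E[\cosh(3\xi_S)e^{-11S}]\leq1$.
\end{lemme}

\textbf{Proof.} Let $\lambda\geq0$, and let $w(u,\rho)\geq0$ be smooth on $[0,s]\times(0,\infty)$ with
\begin{align*}
\partial_uw+\frac12\partial_\rho^2w+\frac1\rho\partial_\rho w-\frac\lambda{2\rho^2}w\leq0.
\end{align*}
By It\^o's formula, $w(u,R_u)e^{-\lambda S_u}$ is a nonnegative local supermartingale. Hence $\E[w(s,R)e^{-\lambda S}]\leq w(0,r)$.

The differential expression vanishes for $w=\rho^p$, $\lambda=p(p+1)$, and for $w=\rho^4+7(s-u)\rho^2$, $\lambda=6$. For $w=\rho^2/(\rho^2+4(s-u))$ and $\lambda=8$, it equals $-\rho^{-2}w(1-w)(1+4w)\leq0$. We obtain, for $p\in\{-4,2,3\}$,
\begin{align*}
\E[e^{p\xi_S-p(p+1)S}]\leq1,\qquad\E[e^{4\xi_S-6S}]\leq1+7\zeta,\qquad\E[e^{-8S}]\leq\frac1{1+4\zeta}.
\end{align*}
H\"older's inequality gives
\begin{align*}
\E[e^{3\xi_S-11S}]&\leq\E[e^{4\xi_S-6S}]^{1/12}\,\E[e^{2\xi_S-6S}]^{1/12}\,\E[e^{3\xi_S-12S}]^{5/6}\leq(1+7\zeta)^{1/12},\\
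\E[e^{-3\xi_S-11S}]&\leq\E[e^{-4\xi_S-12S}]^{3/4}\,\E[e^{-8S}]^{1/4}\leq(1+4\zeta)^{-1/4}.
\end{align*}
It remains to see that $q(\zeta):=(1+7\zeta)^{1/12}+(1+4\zeta)^{-1/4}\leq2$ on $[0,100]$. The derivative $q'$ has the sign of $7(1+4\zeta)^{5/4}-12(1+7\zeta)^{11/12}$, a convex function which is negative at $0$. So $q$ first decreases and then increases. Finally $q(0)=2$ and $q(100)=701^{1/12}+401^{-1/4}<\frac74+\frac14$. \hfill$\square$

\begin{lemme}\label{large}
If $r\geq\sqrt s/10$, then $A_r(h)\leq D_r(h)$.
\end{lemme}

\textbf{Proof.} By Lemma \ref{layer} it suffices to check (\ref{crit}). Assume first that $t_0\leq1/4$. The function
\begin{align*}
\varphi(y):=(\chi''+\chi'-11\chi)(y)-12=\frac12e^{3y}-\frac52e^{-3y}-1
\end{align*}
is increasing. By (\ref{xi}), $\E[\varphi(\xi_t)]=\frac12e^{6t}(e^{6t}-5)-1$, which is negative for $t\leq1/4$ since $e^{3/2}<5$. Lemma \ref{correlation} applies.

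If $t_0>1/4$, then $e^{-11t_0}<1/12$. As $1-\max(a,b)\geq(1-a)(1-b)$ for $a,b\in[0,1]$,
\begin{align*}
12\,\E\int_0^{S\wedge t_0}e^{-11t}dt\geq\frac{12}{11}(1-e^{-11t_0})\big(1-\E[e^{-11S}]\big)\geq1-\E[e^{-11S}].
\end{align*}
By Lemma \ref{bessel}, the last quantity is at least $\E[\chi(\xi_S)e^{-11S}]$. \hfill$\square$

\subsection{Small relative speeds}
When $r$ is small the collision rate is large, but the noise erases almost all the information on the direction. The evenness of $h$ makes this effect of order four.

\begin{lemme}\label{quartic}
For all $k>0$, $D_r(V_kh)\leq\frac{k^4}{16}D_r(h)$.
\end{lemme}

\textbf{Proof.} By (\ref{vmf}), $V_kh$ is a mixture of the functions $h_t$. Thus $D_r(V_kh)\leq D_r(h)$, which settles the case $k\geq2$.

Let $k\leq2$ and let $\tau$ be uniform on $[-1,1]$. Lemma \ref{flat} and $k\leq\sinh k$ give $D_r(V_kh)\leq\mathrm{Var}(\cosh k\tau)D_r(h)$. We have $\mathrm{Var}(\tau^2)=4/45$ and $\mathrm{Var}(\tau^{2n})\leq1/(4n+1)$, so that $\mathrm{Var}(\tau^{2n})\leq1/9$ for all $n\geq1$. Expanding $\cosh$ in a power series and using the triangle inequality,
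\begin{align*}
\mathrm{Var}(\cosh k\tau)^{1/2}\leq\frac{\cosh k-1}3\leq\frac{\cosh2-1}{12}\,k^2\leq\frac{k^2}4.
\end{align*}
\hfill$\square$

\begin{lemme}\label{small}
If $r\leq\sqrt s/10$, then $\tilde A_r(h)\leq D_r(h)$.
\end{lemme}

\textbf{Proof.} Set $\delta=r/\sqrt s\leq1/10$ and $Y=R/\sqrt s$. Then $rR/s=\delta Y$ and
\begin{align*}
1+\frac12\chi(\xi_S)=\frac14\Big(\frac{Y^3}{\delta^3}+2+\frac{\delta^3}{Y^3}\Big).
\end{align*}
By Lemma \ref{quartic},
\begin{align*}
\tilde A_r(h)\leq\frac1{64}\,\E\big[\delta Y^7+2\delta^4Y^4+\delta^7Y\big]\,D_r(h).
\end{align*}
Now $Y\leq\delta+|N|$, where $N$ is a standard Gaussian vector of $\R^3$, and $\E[|N|^8]=945<(2.4)^8$. Hence $\E[Y^j]\leq(2.5)^j$ for $1\leq j\leq8$. Since $(2.5)^7<611$, the above expectation is less than $62$. \hfill$\square$

\subsection{Proof of Theorem \ref{general} in cases (L) and (B3)}
Lemmas \ref{large} and \ref{small} give (\ref{goal}) for all $r>0$. We conclude by Proposition \ref{reduction}. \hfill$\square$

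\appendix
\section{Appendix}

\subsection{An elementary inequality}

\begin{lemme}\label{elementary}
For $a,b,\alpha,\tilde\alpha>0$ and $y\in\R$,
\begin{align*}
\alpha(b-a)y-\tilde\alpha\big[a(e^y-1)+b(e^{-y}-1)\big]\leq\alpha(b-a)\log\frac ba+\frac{(\alpha-\tilde\alpha)^2}{\tilde\alpha}(\sqrt b-\sqrt a)^2.
\end{align*}
\end{lemme}

\textbf{Proof.} Write $y=\log(b/a)+z$ and $\lambda=\alpha/\tilde\alpha$. We have to show that
\begin{align*}
q(\lambda):=\sup_{z\in\R}\big[\lambda(b-a)z-be^z-ae^{-z}+a+b\big]\leq(\lambda-1)^2(\sqrt b-\sqrt a)^2.
\end{align*}
The maximizer solves $be^z-ae^{-z}=\lambda(b-a)$, and $q'(\lambda)=(b-a)z$. Thus $q(1)=q'(1)=0$, and $q''(\lambda)=(b-a)^2/\sqrt{\lambda^2(b-a)^2+4ab}$ is nonincreasing on $[0,\infty)$. So is $q(\lambda)/(\lambda-1)^2=\int_0^1(1-u)q''(1-u+u\lambda)du$. It is therefore at most $q(0)=(\sqrt b-\sqrt a)^2$. \hfill$\square$

\subsection{Smoothing by a nearly constant kernel}

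\begin{lemme}\label{flat}
Let $\tau$ be uniform on $[-1,1]$ and let $w>0$ be a smooth function with $\E[w(\tau)]=1$. Let $V$ be the operator on $\Sp$ with kernel $w(\sigma\cdot\sigma')$. For every integrable $h\geq0$ with $D_r(h)<\infty$,
\begin{align*}
D_r(Vh)\leq\frac{\mathrm{Var}(w(\tau))}{\min w}\,D_r(h).
\end{align*}
\end{lemme}

\textbf{Proof.} We may assume $\av h=1$, so that $Vh\geq\min w$. In the Landau case, $XVh=VXh$ and $\av{Xh}=0$, so we may replace $w$ by $w-1$ in $VXh$. Minkowski's inequality and (\ref{pinsker}) give $\av{|XVh|^2}\leq\mathrm{Var}(w(\tau))\,i(h)$, and the result follows.

In the Boltzmann case we fix $\theta$. Let $h^l$ be the component of $h$ in the space $\mathcal H_l$ of spherical harmonics of degree $l$. Let $w_l$ be the eigenvalue of $V$ on $\mathcal H_l$, so that $\sum_{l\geq1}(2l+1)w_l^2=\mathrm{Var}(w(\tau))$. As in the proof of Lemma \ref{sphere}, we view $d_l:=(h^l)'-h^l$ as a function on $SO(3)$. Since $K_\theta$ is a multiple of the identity on each $\mathcal H_l$, the $d_l$ are orthogonal and $\av{d_l^2}_\theta=\av{(h'-h)d_l}_\theta$.

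The space $\{Y'-Y:Y\in\mathcal H_l\}$ is invariant under left translations and has dimension at most $2l+1$. The sum of the squares of an orthonormal basis of it is constant, equal to its dimension. Thus $\|d_l\|_\infty^2\leq(2l+1)\av{d_l^2}_\theta$, and it follows that $\av{d_l^2}_\theta\leq(2l+1)\av{|h'-h|}_\theta^2$. Therefore
\begin{align*}
\big\langle((Vh)'-Vh)^2\big\rangle_\theta=\sum_{l\geq1}w_l^2\av{d_l^2}_\theta\leq\mathrm{Var}(w(\tau))\av{|h'-h|}_\theta^2.
\end{align*}
We conclude with (\ref{pinsker}) and $(b-a)\log(b/a)\leq(b-a)^2/\min(a,b)$. \hfill$\square$

\subsection{Comparison with Sobolev norms}

\begin{lemme}\label{compare}
Let $f=u^2$, $u\geq0$, be a probability density with finite energy and entropy. For $b\in(0,1)$ and $s>0$,
\begin{align*}
\int(1-e^{-s|\eta|^2})|\hat u(\eta)|^2d\eta\leq E_s(f)\leq C_b\int\min\big\{s|\eta|^2,(s|\eta|^2)^b\big\}|\hat u(\eta)|^2d\eta.
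\end{align*}
\end{lemme}

\textbf{Proof.} By scaling we may take $s=1$. Let $n_y(dv)=M_1(y-v)dv$ and $\Gamma(z)=z^2\log z^2-z^2+1$. Then $E_1(f)=\int e(y)dy$, where
\begin{align*}
e(y)=\int f\log f\,dn_y-\Big(\int f\,dn_y\Big)\log\int f\,dn_y=\inf_{\lambda>0}\int\lambda^2\Gamma(u/\lambda)\,dn_y.
\end{align*}
Since $\Gamma(z)\geq(z-1)^2$ for $z\geq0$, we have $e(y)\geq\mathrm{Var}_{n_y}(u)$. The integral of this variance is $\|u\|_{L^2}^2-\|u*M_1\|_{L^2}^2$, which is the lower bound.

For the upper bound, let $q=6/(3-2b)>2$. We have $\Gamma(z)\leq C((z-1)^2+|z-1|^q)$. Given $k\in\R$, set $\delta=\|u-k\|_{L^q(n_y)}$ and $\lambda=|k|+\delta$. Since $u\geq0$, $\|u-\lambda\|_{L^q(n_y)}\leq2\delta$. Hence
\begin{align*}
e(y)\leq C(\delta^2+\lambda^{2-q}\delta^q)\leq C\delta^2.
\end{align*}
Write $u=u_0+u_1$ with $\hat u_0=\hat u\one_{|\eta|\leq1}$, and choose $k=\int u_0\,dn_y$. The Gaussian Poincar\'e inequality in $L^q$ gives
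\begin{align*}
e(y)\leq C\big(\|\nabla u_0\|_{L^q(n_y)}^2+\|u_1\|_{L^q(n_y)}^2\big).
\end{align*}
Split $\R^3$ into unit cubes $K$. The subadditivity of $t\mapsto t^{2/q}$ and Sobolev's inequality on each cube give, for any function $w$,
\begin{align*}
\int\|w\|_{L^q(n_y)}^2dy\leq C\sum_K\|w\|_{L^q(K)}^2\leq C\|w\|_{H^b(\R^3)}^2.
\end{align*}
Thus $E_1(f)\leq C(\|\nabla u_0\|_{H^b}^2+\|u_1\|_{H^b}^2)$, which is the upper bound. \hfill$\square$

\end{document}
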